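\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\renewcommand{\qedsymbol}{\rule{2mm}{2mm}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\title{Primes of good reduction in the Brauer--Manin obstruction\\ on unirational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
For every prime $p$ we construct a smooth projective unirational variety over $\Q_p(\zeta_p)$ that has good reduction and carries a Brauer class with non-constant evaluation. Its group of zero-cycles of degree zero is therefore non-zero, so the Koll\'ar--Szab\'o vanishing theorem fails without its separability hypothesis. It also follows that Swinnerton-Dyer's question on primes of good reduction has a negative answer for rationally connected varieties. We give an explicit threefold over $\Q$ on which a class obstructs weak approximation at a single place, a prime of good reduction. We also give unirational varieties over totally imaginary fields that have good reduction everywhere and fail weak approximation.

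\section{Introduction}

\subsection{Some classical results on good reduction}

Let $V$ be a smooth projective variety over a $p$-adic field $K$. Write $A_0(V)$ for the Chow group of zero-cycles of degree zero. Koll\'ar and Szab\'o [KSz] proved that $A_0(V)=0$ if $V$ has a smooth projective model whose special fibre is separably rationally connected. Under the same hypothesis, Koll\'ar [Ko2] showed that specialisation is bijective on zero-cycles and on R-equivalence classes. L\"uders [L\"u] extended the statement on zero-cycles to imperfect residue fields. In the situation of [KSz], every class of $\Br V$ is constant on $V(K)$.

Now let $K$ be a number field, and let $S$ be a finite set of places containing the archimedean ones. Assume that $V$ has a smooth projective model outside $S$, and that its geometric Picard group is finitely generated and torsion-free. Swinnerton-Dyer asked [CTS1, Question 1] whether the Brauer--Manin set has the form
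\begin{equation}\label{SD}
V(\mathbf A_K)^{\Br}=Z\times\prod_{v\notin S}V(K_v)
\end{equation}
with $Z$ open and closed in $\prod_{v\in S}V(K_v)$.

Colliot-Th\'el\`ene and Skorobogatov [CTS1] proved this when the transcendental Brauer group is finite and $S$ contains the primes dividing its order. They pointed out that their results apply to rationally connected varieties, under that restriction on $S$. Bright and Newton [BN] then showed that the answer is negative in general. If $H^0(V,\Omega^2)\neq0$, every prime of good ordinary reduction enters the obstruction over some finite extension. Pagano [P1, P2] gave explicit K3 surfaces. Ambrosi, Newton and Pagano [ANP] replaced ordinarity by the assumption that the Hodge numbers do not jump.

\subsection{The problem}

All these counterexamples come from a non-zero $2$-form in characteristic zero. They say nothing about rationally connected varieties, the class for which the Brauer--Manin set is conjectured to be the closure of the rational points. For such a variety the geometric Brauer group is the torsion of $H^3(V(\mathbb C),\Z)$. The positive results leave two questions, which to our knowledge have remained open.
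\begin{enumerate}
\item If a rationally connected variety over a $p$-adic field has good reduction, is $A_0(V)=0$?
\item Does \eqref{SD} hold for rationally connected varieties, even if a prime outside $S$ divides the order of the torsion of $H^3$?
\end{enumerate}
We answer both in the negative, in every residue characteristic.

\subsection{The results}

Throughout, ``unirational'' means unirational over the ground field, and $\zeta_p$ is a primitive $p$-th root of unity. The local statement is the following.

\begin{thm}\label{local}
Let $p$ be a prime and $K=\Q_p(\zeta_p)$. There exist a smooth projective $\cO_K$-scheme $X$ with unirational generic fibre and a class $\alpha\in\Br(X_K)[p]$ such that the evaluation map
\[
\alpha\colon X(L)\longrightarrow\Br(L)[p]=\Z/p
\]
is surjective for every finite extension $L/K$. The relative dimension of $X$ is $3$ if $p=2$, and $2p$ if $p$ is odd.
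\end{thm}

\begin{cor}\label{chow}
For every such $L$, the group $A_0(X_L)$ surjects onto $\Z/p$, and $X(L)$ has at least $p$ R-equivalence classes. The specialisation map on zero-cycles is not injective.
\end{cor}

For $p=2$ the example is defined over $\Q$ and can be written in one line. Let $e_k$ denote the $k$-th elementary symmetric function. Define $X_0$ over $\Z$ by
\begin{equation}\label{solid}
z^2=e_4(\mu_1,\dots,\mu_5),\qquad \mu_1+\dots+\mu_5=0,
\end{equation}
where the $\mu_i$ have weight $1$ and $z$ has weight $2$. It has ten disjoint sections, given by $z=0$ and the permutations of $(0:0:0:1:-1)$.

\begin{thm}\label{explicit}
The blow-up $X$ of $X_0$ along these ten sections is smooth over $\Z[1/15]$, and $X_\Q$ is unirational. There is a class $\alpha\in\Br(X_\Q)[2]$ that vanishes on $X(\Q_v)$ for every place $v\ne2$ and takes both values on $X(\Q_2)$. Hence $X(\Q)$ is not dense in $X(\Q_2)$, although $X$ has good reduction at $2$.
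\end{thm}

Over a larger field one can remove all the bad places and all the real places at once.

\begin{thm}\label{global}
Let $p$ be an odd prime. There exist a totally imaginary number field $K$, a smooth projective $\cO_K$-scheme $X$ with unirational generic fibre, and a class $\alpha\in\Br(X_K)[p]$ with the following property. For every finite extension $K'/K$ and every place $v\mid p$ of $K'$, the class $\alpha$ takes $p$ values on $X(K'_v)$. Hence \eqref{SD} fails whenever $S$ omits a place above $p$, and $X$ fails weak approximation over every finite extension of $K$.
\end{thm}

\subsection{The method}

The Brauer classes are produced by the mechanism of Artin and Mumford [AM]. One writes a symbol in two ways whose ramification loci are disjoint. The difficulty is to do this on a scheme that is smooth at $p$.

For odd $p$ we take a Severi--Brauer fibration with two degenerate fibres, and we let these two fibres come together modulo $p$. The total space is a quotient by a wildly ramified action of $\Z/p$, and we must resolve it smoothly over the base. Proposition~\ref{resolution} does this with one weighted blow-up, followed by Bergh's destackification [Be]. It uses the criterion of Kir\'aly and L\"utkebohmert [KL] and the description of weighted blow-ups by extended Rees algebras, as in [W]. Related weighted blow-ups were used for linear actions in characteristic $p$ in [PRY] and [FL].

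Section~\ref{sec:eval} collects the arithmetic tools, and Section~\ref{sec:two} treats $p=2$. Section~\ref{sec:quot} resolves the quotients, and Section~\ref{sec:odd} treats odd $p$. Section~\ref{sec:comp} compares the examples with the known positive results.

\section{Evaluation of Brauer classes}\label{sec:eval}

In this section we recall the standard facts that we use, all of which are in [CTS2], and we prove two short lemmas.

Let $V$ be a smooth projective variety over a field $K$ of characteristic zero. A class of $\Br K(V)$ lies in $\Br V$ if and only if its residue vanishes at every discrete valuation of $K(V)$ trivial on $K$. It suffices to test the valuations defined by prime divisors of $V$. Residues commute with corestriction. Evaluation on points factors through rational equivalence and R-equivalence. Over a local field it is locally constant, and the points of a non-empty Zariski open subset are dense.

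When $\zeta_p\in K$, we write $(f,g)$ for the symbol of degree $p$. It vanishes if and only if $f$ is a norm from the extension obtained by adjoining a $p$-th root of $g$.

\begin{lm}\label{units}
Let $L$ be a finite extension of $\Q_p(\zeta_p)$, with maximal ideal $\m$. The group $1+\m$ surjects onto $\cO_L^\times/\cO_L^{\times p}$, and the symbol takes all $p$ values on $(1+\m)\times(1+\m)$.
\end{lm}

\begin{proof}
The first claim holds because the residue field is perfect. The symbol is a non-degenerate pairing on $L^\times/L^{\times p}$, a vector space of dimension $[L:\Q_p]+2\ge3$. The units form a hyperplane. Its dimension exceeds half the total, so the pairing does not vanish on it.
\end{proof}

\begin{lm}\label{obstruction}
Let $K$ be a number field and assume $V(K)\ne\emptyset$. If some $\alpha\in\Br V$ is non-constant on $V(K_v)$, then $V$ fails weak approximation, and \eqref{SD} fails for every $S$ not containing $v$.
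\end{lm}

\begin{proof}
Start from a rational point, which lies in the Brauer--Manin set. Replace its component at $v$ by a point where $\alpha$ has another value. The new adelic point is outside the Brauer--Manin set, which is closed and contains $V(K)$.
\end{proof}

\section{The case $p=2$}\label{sec:two}

In this section $X$ is the blow-up of \eqref{solid}. Over $\mathbb C$ it is the resolution of a ten-nodal Artin--Mumford double solid with icosahedral symmetry, see [CPS]. We check its smoothness, construct $\alpha$ and evaluate it. This proves Theorem~\ref{explicit} and the case $p=2$ of Theorem~\ref{local}.

\subsection{The geometry of $X$}

\begin{prop}
The scheme $X$ is smooth over $\Z[1/15]$.
\end{prop}

\begin{proof}
Work over an algebraically closed field of characteristic different from $3$ and $5$. At a singular point of $X_0$, the five derivatives $\partial_ie_4$ are equal. Here $\partial_ie_4$ is the function $e_3$ of the four variables other than $\mu_i$. We distinguish cases by the number of zero coordinates.

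\emph{No $\mu_i$ is zero.} Put $r_i=1/\mu_i$ and $s=\sum r_i$. Then $\partial_ie_4=e_5\,r_i(s-r_i)$, so $r_i\ne r_j$ implies $r_i+r_j=s$. The $r_i$ therefore take at most two values $A$ and $B$, with multiplicities $k\le2$ and $5-k$.
\begin{itemize}
\item If $k=0$, then $\sum\mu_i=0$ gives $5=0$.
\item If $k=1$, then $A+B=s$ gives $3B=0$.
\item If $k=2$, these two relations give $A=-2B$ and $3A+2B=0$. So the characteristic is $2$, and $A=0$.
\end{itemize}
Each case is impossible.

\emph{Only $\mu_5$ is zero.} The equality of the first four derivatives forces $\mu_1=\dots=\mu_4$. Then $4\mu_1=0$, so $\partial_5e_4=4\mu_1^3=0$, whereas $\partial_1e_4=\mu_1^3\neq0$.

\emph{Only $\mu_4$ and $\mu_5$ are zero.} Then $\partial_1e_4=0$ and $\partial_4e_4\neq0$.

So $X_0$ is smooth away from the ten sections. Near $(0:0:0:1:-1)$, set $\mu_4=1$ and let $e_1,e_2,e_3$ refer to $\mu_1,\mu_2,\mu_3$. The equation becomes
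\[
(z^2+e_2)+e_1e_2+e_1e_3=0.
\]
In a chart of the blow-up with exceptional coordinate $\rho$, the equation of $X$ is
\[
(z^2+e_2)+\rho\,e_1e_2+\rho^2e_1e_3=0.
\]
The quadric $z^2+e_2=0$ is smooth in characteristic different from $2$. In characteristic $2$ its only singular point is $(1:1:1:1)$. There the derivative with respect to $\rho$ is $e_1e_2=9\ne0$.
\end{proof}

\begin{prop}
The variety $X_\Q$ is unirational.
\end{prop}

\begin{proof}
Set $\mu_1=1$ and $\delta=(\mu_4-\mu_5)/2$, and again let $e_1,e_2,e_3$ refer to $\mu_1,\mu_2,\mu_3$. Equation \eqref{solid} reads
\[
z^2+e_2\delta^2=\tfrac14e_1^2e_2-e_1e_3 .
\]
This is a conic over $\Q(\mu_2,\mu_3)$, and it splits after adjoining $w$ with $w^2=-e_2$. That relation is linear in $\mu_3$, so the new base field is $\Q(\mu_2,w)$.
\end{proof}

\subsection{The Brauer class}

Let $q_\mu$ be the restriction of the quadratic form $\sum\mu_iv_i^2$ to the hyperplane $\sum v_i=0$. In the basis formed by the differences of consecutive standard vectors, its leading principal minors are
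\[
s_k=e_k(\mu_1,\dots,\mu_{k+1}),\qquad 1\le k\le4.
\]
Put
\[
\alpha=(-s_2,\,-s_1s_3)\in\Br\Q(X).
\]
Both entries have even degree, so this makes sense. On $X$ we have $s_4=z^2$, so $q_\mu$ is similar to the norm form of this quaternion algebra. Consequently every non-degenerate ternary subform of $q_\mu$ defines the conic of $\alpha$, and $\alpha$ splits exactly when $q_\mu$ is isotropic. The same holds at each point of $X$ where $s_1s_2s_3s_4\ne0$.

\begin{lm}\label{rank}
Over a field of characteristic different from $2$, let $\mu\ne0$ satisfy $\sum\mu_i=0$. Then either $q_\mu$ has rank at least $3$, or it contains a hyperbolic plane.
\end{lm}

\begin{proof}
If no $\mu_i$ is zero, $q_\mu$ is the restriction of a non-degenerate form of rank $5$ to a hyperplane, so its rank is at least $3$. If $\mu_j=0$, eliminating $v_j$ gives $q_\mu=\sum_{i\ne j}\mu_iv_i^2$. If its rank is less than $3$, exactly two coefficients are non-zero, and they are opposite.
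\end{proof}

\begin{prop}
The class $\alpha$ lies in $\Br X_\Q$, and it vanishes on $X(\Q_v)$ for every $v\ne2$.
\end{prop}

\begin{proof}
Take a discrete valuation of $\Q(X)$ trivial on $\Q$. Scale $\mu$ to be primitive, and apply Lemma~\ref{rank} to its reduction. In the first case $q_\mu$ has a unimodular ternary subform, so $\alpha$ is unramified. In the second case $q_\mu$ is isotropic over the completion, so $\alpha$ vanishes there. Thus $\alpha\in\Br X_\Q$.

For the second claim it suffices to consider points with $s_1s_2s_3s_4\ne0$. If $v$ is an odd prime, Lemma~\ref{rank} shows that the reduction of $q_\mu$ has a non-degenerate isotropic subform. So $q_\mu$ is isotropic by Hensel's lemma. Over $\mathbb R$, the form $q_\mu$ takes the ten values $\mu_i+\mu_j$. Their sum is zero, so the form is not definite.
\end{proof}

\subsection{Evaluation at $2$}

Consider the two points of $X(\Z_2)$
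\[
(\mu;z)=(1,0,1,-1,-1;\,1),\qquad (\mu;z)=(1,-4,1,1,1;\,\sqrt{-15}).
\]
The triple $(s_1,s_2,s_3)$ equals $(1,1,-1)$ at the first and $(-3,-7,-11)$ at the second. So $\alpha$ takes the values $(-1,1)=0$ and $(7,-33)\neq0$ in $\Br\Q_2$. By reciprocity, $\alpha$ vanishes at $2$ on every rational point. Hence $X(\Q)$ avoids a neighbourhood of the second point. This proves Theorem~\ref{explicit}.

Both points reduce to $\bar P=(1,0,1,1,1;\,1)\in X(\mathbb F_2)$. In the chart $\mu_1=1$, we have at $\bar P$
\[
d(z^2-e_4)=d\mu_3+d\mu_4+d\mu_5=d\mu_2 .
\]
So $d\mu_3,d\mu_4,dz$ form a basis of the cotangent space of the special fibre. The functions $f=-s_2$ and $g=-s_1s_3$ take the value $1$ at $\bar P$, and there $df=d\mu_3$ and $dg=d\mu_3+d\mu_4$. Thus $(f,g,z)$ are \'etale coordinates at $\bar P$.

For any finite extension $L/\Q_2$, the pair $(f,g)$ therefore takes every value of $(1+\m)^2$ on the residue disc of $\bar P$. Lemma~\ref{units} gives Theorem~\ref{local} for $p=2$.

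\section{Smooth models of cyclic quotients}\label{sec:quot}

In this section we resolve certain quotients by a group of prime order, keeping smoothness over the base. We first define the centres that we blow up, then treat pseudo-reflections, and finally prove Proposition~\ref{resolution}.

Let $\ell$ be a prime, and let $R$ be a Dedekind domain of characteristic zero containing a primitive $\ell$-th root of unity $\zeta$. Let $U$ be an integral smooth projective $R$-scheme. Let $\sigma$ be an $R$-automorphism of $U$ of order $\ell$, and put $G=\langle\sigma\rangle$.

\subsection{Admissible centres}

\begin{defi}\label{admissible}
A \emph{weighted centre} is a closed subscheme $\Sigma\subset U$, possibly empty, together with ideal sheaves $(I_n)_{n\in\Z}$ of the following form. Away from $\Sigma$, all the $I_n$ equal $\cO_U$. Near each point of $\Sigma$ there are functions $u_1,\dots,u_d$ that cut out $\Sigma$ and define a smooth morphism to $\A^d_R$. There are also weights $w_i\ge1$ such that $I_n$ is generated by the monomials in the $u_i$ of weight at least $n$.

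The centre is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(i)] For $n\ge0$ and $f\in I_n$, we have $\sigma f-\zeta^{-n}f\in I_{n+1}$.
\item[(ii)] Every point of the fixed subscheme $U^\sigma$ with residue characteristic $\ell$ lies in $\Sigma$. Near such a point, for each $i$ there exist $n\ge0$, $f\in I_n$ and $m\ge1$ such that
\[
mw_i=n+1\qquad\text{and}\qquad\sigma f-\zeta^{-n}f=(\text{unit})\cdot u_i^m .
\]
\end{enumerate}
\end{defi}

To verify (i), it is enough to check that $\sigma$ is the identity on $\Sigma$, and that (i) holds for $f=u_i$ and $n=w_i$.

\begin{prop}\label{resolution}
If an admissible centre exists, then there are a smooth projective $R$-scheme $X$ and a birational morphism $X\to U/G$ that is an isomorphism over $(U\setminus U^\sigma)/G$.
\end{prop}

\subsection{Pseudo-reflections}

The next lemma is due to Kir\'aly and L\"utkebohmert [KL]. We include a proof that covers all residue characteristics.

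\begin{lm}\label{reflection}
Let $G=\langle\sigma\rangle$ of order $\ell$ act faithfully on a local domain $(A,\m)$. Assume that the ideal $J$ generated by the elements $\sigma a-a$ is principal and contained in $\m$. Then $A$ is free of rank $\ell$ over $A^G$.
\end{lm}

\begin{proof}
Choose $y$ such that $\sigma y-y$ generates $J$. The automorphism $\sigma$ is trivial on $A/\m$, and it acts on the line $J/\m J$ by a scalar $c$. Thus
\[
\sigma^ky-y\equiv(1+c+\dots+c^{k-1})(\sigma y-y)\pmod{\m J}.
\]
Taking $k=\ell$ shows that either $c$ is a primitive $\ell$-th root of unity, or $c=1$ and the residue characteristic is $\ell$. In both cases $\sigma^ky-y$ generates $J$ for $0<k<\ell$.

Given $a\in A$, we may therefore define elements of $A$ by
\[
a_0=a,\qquad a_k=\frac{\sigma a_{k-1}-a_{k-1}}{\sigma^ky-y}\quad(0<k<\ell).
\]
These are Newton's divided differences for the values $\sigma^ia$ at the nodes $\sigma^iy$. So the unique polynomial $P$ of degree less than $\ell$ with $P(\sigma^iy)=\sigma^ia$ for all $i$ has coefficients in $A$. By uniqueness its coefficients are invariant. Hence $1,y,\dots,y^{\ell-1}$ is a basis of $A$ over $A^G$.
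\end{proof}

\subsection{Proof of Proposition~\ref{resolution}}

\emph{Step 1: the Rees algebra.} Put
\[
\mathcal R=\bigoplus_{n\in\Z}I_ns^{-n}\subset\cO_U[s,s^{-1}],\qquad u_i'=u_is^{-w_i}.
\]
Near $\Sigma$ we have $\mathcal R=\cO_U[s,u_1',\dots,u_d']/(u_i-s^{w_i}u_i')$. Indeed, this is clear for $U=\A^d_R$, and it is preserved by flat base change. So $\Spec\mathcal R$ is locally smooth over $\A^{d+1}_R$, and hence smooth over $R$.

Let $\widetilde U\subset\Spec\mathcal R$ be the complement of the common zero locus of the terms with $n>0$. Near $\Sigma$ it is the locus where some $u_i'$ is invertible. Over $U\setminus\Sigma$ it is $(U\setminus\Sigma)\times\Gm$. The grading gives an action of $\Gm$. We extend $\sigma$ by setting
\[
\sigma s=\zeta^{-1}s .
\]
The two actions commute.

\smallskip
\emph{Step 2: the fixed subscheme of $\sigma$ on $\widetilde U$ is the divisor $s=0$.} For $f\in I_n$ with $n\geq0$, put $f'=fs^{-n}$. Then
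\begin{equation}\label{difference}
\sigma f'-f'=\zeta^n(\sigma f-\zeta^{-n}f)\,s^{-n},
\end{equation}
which lies in $s\mathcal R$ by (i). The terms with $n<0$ lie in $s\mathcal R$ already. So the ideal of the fixed subscheme is contained in $(s)$. We check equality at each point of $\widetilde U$.

If the residue characteristic is not $\ell$, then $\sigma s-s=(\zeta^{-1}-1)s$ generates $(s)$. Suppose that it is $\ell$. If the point does not lie over $\Sigma$, it is not fixed, by (ii), and both ideals are trivial. If it lies over $\Sigma$, some $u_i'$ is invertible there. For the function $f$ given by (ii), formula \eqref{difference} becomes
\[
\sigma f'-f'=(\text{unit})\cdot s\,(u_i')^m,
\]
and this generates $(s)$.

\smallskip
\emph{Step 3: the quotient $W=\widetilde U/G$ is smooth over $R$.} The scheme $\widetilde U$ is quasi-projective, so $W$ exists and is of finite type over $R$. The map $\widetilde U\to W$ is \'etale where the action is free. It is flat at the fixed points, by Step 2 and Lemma~\ref{reflection}. Smoothness over $R$ descends along this finite, flat, surjective morphism.

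\smallskip
\emph{Step 4: the stack $\mathcal X=[W/\Gm]$.} It is smooth over $R$. Let $B=\Proj\bigoplus_{n\ge0}I_n$ be the weighted blow-up, which is projective over $R$. The morphism $\widetilde U\to B$ is affine, and its functions of degree zero form $\cO_B$. The same therefore holds for $W\to B/G$.

Locally on $B/G$ there is an invertible homogeneous function on $\widetilde U$ of positive degree. Its norm is such a function on $W$, of some degree $N$. Setting this norm equal to $1$ presents $\mathcal X$ locally as the quotient of an affine scheme by $\mu_N$. So $\mathcal X$ has finite inertia, diagonalisable stabilisers and coarse space $B/G$. Over $(U\setminus U^\sigma)/G$, the morphism $\mathcal X\to U/G$ is an isomorphism.

\smallskip
\emph{Step 5: destackification.} We use Bergh's theorem [Be, Theorem 1.2], which says the following. Let $\mathcal X$ be smooth and of finite presentation over a quasi-compact base, with finite inertia and diagonalisable stabilisers. Then there is a finite sequence $\mathcal X'\to\mathcal X$ of blow-ups along smooth centres and root constructions along smooth divisors, such that the coarse space of $\mathcal X'$ is smooth over the base. The sequence is functorial for smooth stabiliser-preserving morphisms.

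Let $X$ be the coarse space of $\mathcal X'$. Blow-ups induce projective morphisms of coarse spaces, and root constructions do not change them. So $X$ is projective over $R$. Functoriality, applied to the structure morphism to $\Spec R$, shows that nothing is modified over the open subset where $\mathcal X$ is a scheme. \qed

\section{The case of odd $p$}\label{sec:odd}

In this section $p$ is odd. We apply Proposition~\ref{resolution} twice, first with $\ell=p$ and then with $\ell=2$. We then construct the Brauer class and deduce the remaining statements of the introduction.

\subsection{The data}

Let $R$ be a Dedekind domain containing $\zeta=\zeta_p$, with fraction field $K$ of characteristic zero. Put $\lambda=1-\zeta$. We assume given the following.
\begin{enumerate}
\item[(D1)] An isogeny $\psi\colon\widetilde E\to E$ of elliptic curves over $R$ with kernel $\mu_p$.
\item[(D2)] If $2$ is not invertible in $R$, a section $\varepsilon$ of $E$ of order $2$ that is disjoint from the zero section.
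\item[(D3)] An element $a\in R$ such that, with $b=a+\lambda^p$, the elements $a^2-1$, $b^2-1$ and $ab-1$ are units.
\end{enumerate}

\begin{lm}\label{data}
Such data exist for $R=\Z_p[\zeta]$, and for the ring of integers $R$ of some number field.
\end{lm}

\begin{proof}
In the local case, take an elliptic curve over $\mathbb F_p$ with exactly $p$ points, which exists by Deuring's theorem. Let $\widetilde E$ be any lift. The \'etale quotient of $\widetilde E[p]$ is $\Z/p$, so its connected part is $\mu_p$ by Cartier duality. Put $E=\widetilde E/\mu_p$ and $a=0$.

In the global case, choose an imaginary quadratic field $k$ in which $2$ and $p$ split, for instance $\Q(\sqrt{1-8p})$. Let $E$ have complex multiplication by $\cO_k$. Over a large enough number field containing $k$ and $\zeta$, it has good reduction everywhere [ST], and $E[2p]$ is rational.

For $\ell\in\{2,p\}$, write $\ell=\mathfrak l\bar{\mathfrak l}$, so that $E[\ell]=E[\mathfrak l]\times E[\bar{\mathfrak l}]$. At each prime above $\ell$ the reduction is ordinary, so one of the two factors is \'etale. The sum of generators of the two factors is therefore a section of order $\ell$ disjoint from zero.

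For $\ell=2$ this gives $\varepsilon$. For $\ell=p$ it gives a closed subgroup $\Z/p\subset E$, and we take for $\psi$ the dual of $E\to E/(\Z/p)$. Finally, adjoin a root $a$ of the monic equation
\[
(a^2-1)\bigl((a+\lambda^p)^2-1\bigr)\bigl(a(a+\lambda^p)-1\bigr)=1 .\qedhere
\]
\end{proof}

\subsection{The first quotient}

\emph{A cyclic cover of the line.} Let $Y=\PP^1_R$, with coordinate $r$. Let $\sigma$ act by $\sigma r=\zeta r+1$. It has order $p$. The function $\theta=1-\lambda r$ satisfies
\[
\sigma\theta=\zeta\theta,\qquad \sigma r-r=\theta .
\]
Since $p$ is a unit times $\lambda^{p-1}$, the invariant function $\varphi=(1-\theta^p)/\lambda^p$ is a monic polynomial of degree $p$ in $R[r]$. So $Y/\langle\sigma\rangle$ is a projective line, on which we use the coordinate $x=a+1/\varphi$. Then
\begin{equation}\label{kummer}
\theta^p=\frac{x-b}{x-a}.
\end{equation}
The cover is a $\Z/p$-torsor outside $D=\{x=a\}\cup\{x=b\}$. In characteristic $p$ the only fixed point is $v=0$, where $v=1/r$. We have $\sigma v=v/(\zeta+v)$, and therefore
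\begin{equation}\label{vshift}
\sigma v-\zeta^{-1}v=-\frac{v^2}{\zeta(\zeta+v)}.
\end{equation}

\smallskip
\emph{A projective bundle.} The $\mu_p$-torsor $\psi$ has a class $\tau\in H^1(E,\mu_p)$. Locally on $E$,
\[
\psi_*\cO_{\widetilde E}=\cO_E[T]/(T^p-t),
\]
where $t$ is a unit and $T$ is well defined up to a unit of $\cO_E$. Let $\mathbf P\to E$ be the projective bundle of this locally free sheaf. It has homogeneous coordinates $Z_i=T^i$, with $Z_{i+p}=tZ_i$. Multiplication by $T$ defines an automorphism $\sigma$ of $\mathbf P$ of order $p$, with $\sigma Z_i=Z_{i+1}$.

At a fixed point all the $Z_i$ are non-zero. On the open set where this holds, put $z_i=Z_{i+1}/Z_i$ for $i\in\Z/p$. This open set is given by
\begin{equation}\label{norm}
z_0z_1\cdots z_{p-1}=t,\qquad\text{with}\quad\sigma z_i=z_{i+1}.
\end{equation}
The fixed subscheme is $\Gamma=\{z_0=\dots=z_{p-1}\}$, which is isomorphic to $\widetilde E$. In particular $\Gamma$ is smooth over $R$, of codimension $p-1$ in $\mathbf P$.

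Define linear forms in the $z_i$ by
\begin{equation}\label{jordan}
y_0=z_0,\qquad y_{k+1}=\sigma y_k-\zeta^{-k}y_k .
\end{equation}
Then $y_p=(\sigma^p-1)z_0=0$. Each $y_k$ is obtained from $z_0$ by a monic polynomial of degree $k$ in $\sigma$, and for $k\ge1$ this polynomial is divisible by $\sigma-1$. So $y_1,\dots,y_{p-1}$ span the same $R$-module as the differences $z_i-z_j$, and they cut out $\Gamma$. A change of $T$ multiplies all the $y_k$ by the same unit of $\cO_E$.

\smallskip
\emph{The quotient.} Let $\sigma$ act diagonally on $U=\mathbf P\times_RY$. Put
\[
S=E\times_R\PP^1,\qquad S^\circ=E\times_R(\PP^1\setminus D).
\]

\begin{prop}\label{first}
There are a smooth projective $R$-scheme $X_1$ and a morphism $\pi\colon X_1\to S$ that is a Severi--Brauer scheme of relative dimension $p-1$ over $S^\circ$. Moreover
\[
\Bigl(t,\frac{x-b}{x-a}\Bigr)=0\quad\text{in }\Br K(X_1),
\]
and $\pi$ acquires a rational section after base change along $\psi$.
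\end{prop}

\begin{proof}
Let $\Sigma=\Gamma\times\{v=0\}$. It is smooth over $R$, of codimension $p$, and it is cut out by $v,y_1,\dots,y_{p-1}$. These functions therefore define a smooth morphism near $\Sigma$. Give $v$ the weight $1$ and $y_k$ the weight $k$. The resulting ideals do not depend on $T$, so we obtain a weighted centre.

It is admissible. Condition (i) follows from \eqref{vshift} and \eqref{jordan}. All the fixed points of characteristic $p$ lie in $\Sigma$. For the coordinate $v$, condition (ii) is \eqref{vshift}, with $f=v$, $n=1$ and $m=2$. For the coordinate $y_k$, it is \eqref{jordan}, with $f=y_{k-1}$, $n=k-1$ and $m=1$.

Let $X_1\to U/\langle\sigma\rangle$ be given by Proposition~\ref{resolution}. Over $S^\circ$ the action is free, so $X_1$ is an \'etale form of $\mathbf P$ there.

The cyclic extension $K(U)/K(X_1)$ is generated by $\theta$, and $t$ is the norm of $z_0$ by \eqref{norm}. Together with \eqref{kummer}, this shows that the symbol vanishes. Finally, the invariant subscheme $\Gamma\times Y$ has quotient $\widetilde E\times\PP^1$, which gives the rational section.
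\end{proof}

\subsection{The second quotient}

Let $\iota$ be the involution $(P,x)\mapsto(-P,1/x)$ of $S$. Condition (D3) says that $D$ is disjoint from its image under $x\mapsto1/x$. So $S=S^\circ\cup\iota(S^\circ)$, and the fixed points of $\iota$ lie in $S^\circ\cap\iota(S^\circ)$. Put
\[
X_2=\{(m,m')\in X_1\times_RX_1:\ \pi(m')=\iota(\pi(m))\}.
\]
At each point of $X_2$, at least one of the two projections to $X_1$ is smooth, because $\pi$ is smooth over $S^\circ$. So $X_2$ is smooth and projective over $R$. Each of its components dominates $S$, and its generic fibre over $S$ is geometrically integral, so $X_2$ is integral. Let $\kappa$ be the involution $(m,m')\mapsto(m',m)$.

\begin{prop}\label{second}
There is a smooth projective $R$-scheme $X$ of relative dimension $2p$ that is birational to $X_2/\kappa$. Its generic fibre is unirational.
\end{prop}

\begin{proof}
We apply Proposition~\ref{resolution} with $\ell=2$. If $2$ is invertible in $R$, the empty centre is admissible. Otherwise let
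\[
\Sigma=\{(m,m):\ \pi(m)=(0,1)\ \text{or}\ \pi(m)=(\varepsilon,1)\},
\]
with $I_n$ the powers of its ideal. An elliptic curve in characteristic $2$ has at most one point of order $2$. So $\Sigma$ contains all the fixed points of characteristic $2$.

Let $u$ be the standard parameter at the origin of a local Weierstrass model of $E$, translated by $\varepsilon$ when we work near $\varepsilon$. Let $c_1,\dots,c_{p-1}$ be local coordinates on the fibres of $\pi$, and put $\delta_j=c_j(m')-c_j(m)$. The functions $u$, $x-1$ and $\delta_j$ cut out $\Sigma$ and define a smooth morphism. We have
\[
\kappa u+u=-a_1u^2+\cdots,\qquad \kappa(x-1)+(x-1)=\frac{(x-1)^2}{x},
\]
\[
\kappa\delta_j+\delta_j=0,\qquad \kappa\bigl(c_j(m)\bigr)-c_j(m)=\delta_j .
\]
Here $a_1$ is the usual Weierstrass coefficient. It is a unit at the primes above $2$, because (D2) forces ordinary reduction there. These formulas give (i) and (ii), so $X$ exists.

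For unirationality, put $\widetilde S=\widetilde E\times\PP^1$ and lift $\iota$ by the same formula. The generic fibre of $X_2/\kappa\to S/\iota$ is the Weil restriction, along $K(S)/K(S/\iota)$, of the generic fibre of $\pi$. By Proposition~\ref{first}, over $K(\widetilde S/\iota)$ it becomes a Weil restriction of $\PP^{p-1}$, which is rational.

It remains to see that $K(\widetilde S/\iota)$ is purely transcendental over $K$. Write $\widetilde E_K$ as $\eta^2=\xi^3+A\xi+B$, and put $y=(x-1)/(x+1)$. The involution changes the signs of $\eta$ and $y$, so its field of invariants is $K(\xi,\eta y)$.
\end{proof}

\subsection{The Brauer class}

We regard $K(S)$ as a subfield of $K(X_2)$ through $(m,m')\mapsto\pi(m)$. Then $\kappa$ restricts to $\iota$. Put
\[
g=\frac{x-a}{ax-1},\qquad \beta=(t,g)\in\Br K(X_2).
\]
We have $\iota^*\tau=-\tau$ and $\iota^*g=1/g$. So $\beta$ is invariant under $\kappa$.

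\begin{prop}\label{class}
The class $\beta$ lies in $\Br(X_{2,K})$. Its corestriction $\alpha$ to $K(X)$ lies in $\Br(X_K)[p]$ and restricts to $2\beta$.
\end{prop}

\begin{proof}
Pulling back the relation of Proposition~\ref{first} by the two projections gives
\[
\Bigl(t,\frac{x-b}{x-a}\Bigr)=0,\qquad\Bigl(t,\frac{bx-1}{ax-1}\Bigr)=0 .
\]
Hence $\beta=(t,g')$, where $g'=(x-b)/(bx-1)$.

The class $\tau$ is defined on all of $E$. So $\beta$ is unramified wherever $g$ is invertible, and also wherever $g'$ is invertible. These two open sets cover $X_{2,K}$, because the subsets $\{a,1/a\}$ and $\{b,1/b\}$ of $\PP^1(K)$ are disjoint. Thus $\beta\in\Br(X_{2,K})$.

Since $X_{2,K}$ is smooth and projective, $\beta$ has zero residue at every discrete valuation trivial on $K$. The same then holds for its corestriction, so $\alpha\in\Br X_K$. The restriction of $\alpha$ is $\beta+\kappa^*\beta=2\beta$.
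\end{proof}

\begin{prop}\label{surjective}
Let $L$ be a finite extension of $\Q_p$, with an injective homomorphism $R\to\cO_L$. Then $\alpha\colon X(L)\to\Br(L)[p]$ is surjective.
\end{prop}

\begin{proof}
Take $P\in E(\cO_L)$ and $x\in1+\m$. The point $(P,x)$ is an $\cO_L$-point of $S^\circ\cap\iota(S^\circ)$. The fibre of $X_2$ above it is a product of two Severi--Brauer schemes over $\cO_L$. Since $\Br\cO_L=0$, this fibre has a section, and the value of $\beta$ there is $(\tau(P),g(x))$.

By Lang's theorem and Hensel's lemma, $H^1(\cO_L,\widetilde E)=0$. So the map
\[
\tau\colon E(\cO_L)\longrightarrow H^1(\cO_L,\mu_p)=\cO_L^\times/\cO_L^{\times p}
\]
is surjective. Since $a^2-1$ is a unit, $g$ is an automorphism of $\PP^1_{\cO_L}$. As $g(1)=-1$, it maps $1+\m$ onto $-1+\m$. By Lemma~\ref{units}, $\beta$ takes all $p$ values on $X_2(L)$.

By local constancy, it takes them on the open set where $X_2\dashrightarrow X$ is defined. There $\alpha$ pulls back to $2\beta$, and $2$ is prime to $p$.
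\end{proof}

\subsection{Proof of Theorems~\ref{local} and~\ref{global} and of Corollary~\ref{chow}}

For odd $p$, Theorem~\ref{local} follows from Propositions~\ref{second}, \ref{class} and~\ref{surjective}, applied to the local data of Lemma~\ref{data}.

Apply the same propositions to the global data. The field $K$ contains $\zeta_p$, so it is totally imaginary. The variety $X_K$ is unirational, so it has a rational point. Lemma~\ref{obstruction} then completes the proof of Theorem~\ref{global}.

For Corollary~\ref{chow}, evaluation of $\alpha$ is a homomorphism $A_0(X_L)\to\Z/p$, and it is constant on R-equivalence classes. This gives the first two claims. The geometric generic fibre is unirational, hence simply connected. By specialisation of the fundamental group, the geometric special fibre is simply connected too. The unramified class field theory of Kato and Saito [KaS] then shows that $A_0$ of the special fibre vanishes. \qed

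\section{Comparison with the positive results}\label{sec:comp}

In this section we explain in what sense the examples are optimal.

\subsection{The ground field}

Let $V$ be a rationally connected variety over a number field, and let $v\mid p$ be a place of good reduction with absolute ramification index $e$. Bright and Newton [BN, Theorem D] proved that all Brauer classes are constant on $V(K_v)$ if $e<p-1$ and the special fibre has no non-zero $1$-form. They also observed that the second condition is automatic when $e=1$ and $p>2$.

So over $\Q$, no odd prime of good reduction enters the obstruction. Theorem~\ref{explicit} shows that the prime $2$ does. This determines exactly which good primes can occur for rationally connected varieties over $\Q$. Over $\Q_p(\zeta_p)$ we have $e=p-1$, so Theorem~\ref{local} reaches the first ramification index that their inequality excludes.

\subsection{The dimension and the special fibre}

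A rationally connected variety of dimension at most two has trivial geometric Brauer group. It therefore satisfies \eqref{SD}, by [CTS1]. So the dimension in Theorem~\ref{explicit} is the smallest possible. We do not know the smallest dimension for odd $p$.

By [KSz], the special fibres in Theorem~\ref{local} are not separably rationally connected. More precisely, the evaluation of $\alpha$ stays non-constant over all finite extensions, so by [ANP] the special fibre carries a non-zero $2$-form. That form does not lift to characteristic zero. Forms arising in this way from inseparable covers were used by Koll\'ar [Ko1] to prove non-rationality. In our examples it is the torsion of $H^3$, and not a $2$-form on the generic fibre, that supplies the Brauer class.

\section*{Bibliography}

\begin{description}
\item[{[AM]}] M. Artin, D. Mumford, Some elementary examples of unirational varieties which are not rational, Proc. London Math. Soc. 25 (1972).
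\item[{[ANP]}] E. Ambrosi, R. Newton, M. Pagano, Wild Brauer classes via prismatic cohomology, arXiv:2509.22025.
\item[{[Be]}] D. Bergh, Functorial destackification of tame stacks with abelian stabilisers, Compositio Math. 153 (2017).
\item[{[BN]}] M. Bright, R. Newton, Evaluating the wild Brauer group, Invent. Math. 234 (2023).
\item[{[CPS]}] I. Cheltsov, V. Przyjalkowski, C. Shramov, Quartic double solids with icosahedral symmetry, arXiv:1508.07282.
\item[{[CTS1]}] J.-L. Colliot-Th\'el\`ene, A. N. Skorobogatov, Good reduction of the Brauer--Manin obstruction, Trans. Amer. Math. Soc. 365 (2013).
\item[{[CTS2]}] J.-L. Colliot-Th\'el\`ene, A. N. Skorobogatov, The Brauer--Grothendieck group, Springer, 2021.
\item[{[FL]}] L. Fan, H. Li, Resolutions of linear $p$-cyclic quotient singularities, arXiv:2609.07182.
\item[{[KaS]}] K. Kato, S. Saito, Unramified class field theory of arithmetical surfaces, Ann. of Math. 118 (1983).
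\item[{[KL]}] F. Kir\'aly, W. L\"utkebohmert, Group actions of prime order on local normal rings, Algebra Number Theory 7 (2013).
\item[{[Ko1]}] J. Koll\'ar, Nonrational hypersurfaces, J. Amer. Math. Soc. 8 (1995).
\item[{[Ko2]}] J. Koll\'ar, Specialization of zero cycles, Publ. Res. Inst. Math. Sci. 40 (2004).
\item[{[KSz]}] J. Koll\'ar, E. Szab\'o, Rationally connected varieties over finite fields, Duke Math. J. 120 (2003).
\item[{[L\"u]}] M. L\"uders, Zero-cycles in families of rationally connected varieties, arXiv:2211.04300.
\item[{[P1]}] M. Pagano, An example of a Brauer--Manin obstruction to weak approximation at a prime with good reduction, arXiv:2102.08022.
\item[{[P2]}] M. Pagano, The role of primes of good reduction in the Brauer--Manin obstruction, arXiv:2307.16030.
\item[{[PRY]}] Q. Posva, L. R\"osler, T. Yasuda, On linear $\alpha_p$-quotients, arXiv:2603.07152.
\item[{[ST]}] J.-P. Serre, J. Tate, Good reduction of abelian varieties, Ann. of Math. 88 (1968).
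\item[{[W]}] J. W{\l}odarczyk, Functorial resolution by torus actions, arXiv:2203.03090.
\end{description}

\end{document}
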